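\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,geometry,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\s}{\mathbf{s}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\J}{\mathcal{J}}

\title{On the melting of a domain wall in the Heisenberg chain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Two uniformly magnetized halves of an isotropic Heisenberg chain are joined at an angle $\theta$. We prove that for every $0<\theta<\pi$ and every value of the spin, including the classical limit, the magnetization carried across the junction up to time $t$ is of exact order $\sqrt t$. The proof does not require the chain to be integrable. It follows the scattering data of a neighbouring integrable chain, whose evolution at low frequency is correct up to an error controlled by the energy.
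\end{abstract}

\tableofcontents

\section{Introduction}

This paper concerns the large time behaviour of the Heisenberg chain
\begin{equation}\label{chain}
\partial_t\s_n=\s_n\times(\s_{n-1}+\s_{n+1}),\qquad n\in\Z .
\end{equation}
In the classical chain the $\s_n$ are unit vectors of $\mathbb R^3$. In the quantum chain of spin $S\in\{\frac12,1,\frac32,\dots\}$ they are the spin operators divided by $S$, and \eqref{chain} is the Heisenberg equation of the Hamiltonian
$$H=S\sum_ne_n,\qquad e_n=1-\s_n\cdot\s_{n+1}\geq0 .$$
We refer to the classical chain as $S=\infty$. For $S=\frac12$ the model is solvable by the Bethe ansatz. For all the other values it is regarded as non-integrable; see \cite{SS} for rigorous results in this direction.

A \emph{domain wall} is given by unit vectors $A_n$ such that, for some integer $\ell\geq0$,
$$A_n=A^-\quad(n\leq-\ell),\qquad A_n=A^+\quad(n>\ell).$$
It is \emph{sharp} if $\ell=0$. Its angle $\theta\in(0,\pi]$ is the angle between $A^-$ and $A^+$, and its energy is
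$$E=\sum_n(1-A_n\cdot A_{n+1}).$$
The classical chain starts from $\s_n(0)=A_n$. The quantum chain starts from the product state $\Psi$ determined by $(A_n\cdot\s_n)\Psi=\Psi$. Brackets denote expectations in $\Psi$, and are to be ignored when $S=\infty$. The melting of the wall is measured by the transferred magnetization
\begin{equation}\label{m}
m(t)=\frac{A^--A^+}{|A^--A^+|}\cdot\sum_{n\geq1}\big(\langle\s_n(t)\rangle-A_n\big).
\end{equation}

The expected size of $m(t)$ can be read from the continuum limit. For $S=\infty$ define a polygonal line by
\begin{equation}\label{polygon}
X_n-X_{n-1}=\s_n,\qquad\partial_tX_n=\s_n\times\s_{n+1},\qquad X_0(0)=0 .
\end{equation}
This is a discretization of the binormal flow $\chi_t=\chi_x\times\chi_{xx}$, whose tangent vector solves the Landau--Lifshitz equation (see \cite{SSB} for this limit). Seen from far away, a domain wall is a corner. In the continuum a corner is resolved by a selfsimilar solution.

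\medskip
\noindent{\bf Theorem} (Guti\'errez--Rivas--Vega \cite{GRV}) {\it Let $0<\theta<\pi$, and define $a>0$ by $\cos\frac\theta2=e^{-\pi a^2/2}$. There is an arclength parametrized curve $G$, with Frenet frame $(T,\mathbf n,\mathbf b)$, curvature $a$ and torsion $\xi/2$, such that
\begin{equation}\label{GRV}
G(\xi)=\xi T(\xi)+2a\mathbf b(\xi),\qquad\lim_{\xi\to\pm\infty}\big(G(\xi)-\xi A^\pm\big)=0 .
\end{equation}
The family $\chi(t,x)=\sqrt t\,G(x/\sqrt t)$ solves the binormal flow for $t>0$.}
\medskip

The stability of $\chi$ within the continuum equation has been studied by Banica and Vega, see for instance \cite{BV}. Its scaling suggests that $m(t)$ is of order $\sqrt t$ when $\theta<\pi$.

For the chain this law has been observed in many simulations. After the work \cite{GKSS} on the antiparallel wall $\theta=\pi$, Ljubotina, \v Znidari\v c and Prosen \cite{LZP} found diffusive melting of tilted walls for $S=\frac12$. Gamayun, Miao and Ilievski \cite{GMI} related it to the selfsimilar solution, and explained why a logarithmic correction should appear at $\theta=\pi$; see also \cite{MMK,MPP}. Medenjak and De Nardis \cite{MD} simulated tilted and antiparallel walls for $S=1$, and found the behaviour of the integrable continuum model. McRoberts, Bilitewski, Haque and Moessner \cite{MBHM} observed diffusive melting for $S=\infty$. The review \cite{BGI} notes that these phenomena seem to be independent of integrability.

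We know of no published proof of the diffusive law for any of these chains. The exact formulas of \cite{St,STW} are for $S=\frac12$ and $\theta=\pi$. For general $S$, conservation of the energy gives only $m(t)=O(t^{2/3})$. The difficulty is that a sharp wall excites all the frequencies of the lattice with an amplitude that is not small, and nothing is known about the fate of these excitations.

Our main result is the following.

\begin{theorem}\label{main}
Let $S\in\{\frac12,1,\frac32,\dots,\infty\}$ and $\lambda=\sqrt{1-1/(4S^2)}$. Consider a domain wall of angle $\theta$ and energy $E$. There are $c,C,t_0>0$ such that for all $t\geq t_0$:

(i) if $\theta<\pi$, then $m(t)\leq C\sqrt t$;

(ii) if $\lambda E<2\sin\frac\theta2$, then $m(t)\geq c\sqrt t$.
\end{theorem}

A sharp wall has $E=2\sin^2\frac\theta2$, so for it the condition in (ii) reads $\lambda\sin\frac\theta2<1$. This gives the diffusive law at every angle below $\pi$.

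\begin{corollary}\label{sharp}
For every $S\leq\infty$ and every $0<\theta<\pi$, the sharp wall satisfies
$$c\sqrt t\leq m(t)\leq C\sqrt t\qquad\text{for all }t\geq t_0 .$$
If $S<\infty$, the lower bound holds also for $\theta=\pi$.
\end{corollary}

The only sharp wall left out of the lower bound is the classical antiparallel one. It is stationary, and it gives equality in the condition of (ii). The isotropic wall of \cite{MBHM}, which has one spin on the bisector, has $E=2-2\cos\frac\theta2$ and is covered for all $\theta<\pi$.

Here is the idea of the proof. We attach to the chain the monodromy matrix of the integrable chain with the same spin, that is of the Ishimori chain \cite{Is,FT} or of the Takhtajan--Babujian chain \cite{Ta,Bab}. Under \eqref{chain} it does not evolve exactly. However, at frequency $\kappa$ the error is $\kappa^2$ times a sum of local terms, each dominated by $e_n$. The frequencies $|\kappa|\lesssim t^{-1/2}$ therefore stay under control up to time $t$. A Plancherel identity expresses $m(t)$ as an integral over $\kappa$, in which the remaining frequencies contribute $O(\sqrt t)$ for trivial reasons. For the lower bound we compute the constant in the error, and find it strictly smaller than the main term.

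The algebra we use is that of the inverse scattering method: Sutherland's telescoping identity \cite{Su} and the quantum determinant \cite{KBI}. The Plancherel identity is of the kind found in nonlinear Fourier analysis \cite{TT}. Following scattering data along a perturbed flow is a classical idea, see \cite{KM,DZ}. In Theorem \ref{main}, though, neither the perturbation nor the solution is small, and no dispersive estimate is used.

For the classical chain we can also identify the profile, with an error that depends on the energy and not on the time.

\begin{theorem}\label{profile}
Let $S=\infty$ and $\theta<\pi$. For all $t\geq\ell+2$ and $|n|\leq t$,
\begin{equation}\label{rate}
|X_n(t)-\chi(t,n)|\leq C\big(E^{3/4}t^{1/2}+t^{1/3}+\ell\log t\big).
\end{equation}
The constant depends only on $\theta$, and is bounded when $\theta$ stays away from $\pi$. Moreover, for every $K>0$,
\begin{equation}\label{tangent}
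\limsup_{t\to\infty}\frac1{\sqrt t}\sum_{|n|\leq K\sqrt t}\Big|\s_n(t)-T\Big(\frac n{\sqrt t}\Big)\Big|^2\leq C(\theta,K)\,E^{3/4}.
\end{equation}
\end{theorem}

A wall that turns uniformly over $2\ell$ sites has $E=O(1/\ell)$. Hence, at any angle $\theta<\pi$, the selfsimilar profile is obtained even if the limit $t\to\infty$ is taken before the long wave limit $\ell\to\infty$.

Our last result is that the upper bound holds for a general class of isotropic ferromagnets.

\begin{theorem}\label{range}
Let $S<\infty$. Let $h\geq0$ be a rotation invariant operator on the sites $0,\dots,r$. Assume that $h$ is real in the standard basis, and that its kernel is the multiplet of maximal total spin. Then Theorem \ref{main} (i) holds for the Hamiltonian $\sum_nh_n$, where $h_n$ is the translate of $h$ by $n$.
\end{theorem}

This includes all Hamiltonians $\sum_n\sum_{d\leq r}J_d(1-\s_n\cdot\s_{n+d})$ with $J_1>0$ and $J_d\geq0$.

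\begin{remark}
We determine the order of $m(t)$, but we do not prove that $m(t)/\sqrt t$ converges. Nor do we prove the logarithmic correction expected at $\theta=\pi$.
\end{remark}

In \S\ref{secmono} we introduce the monodromy matrix and compute its time derivative. The two parts of Theorem \ref{main} are proved in \S\ref{secdiff}. Theorem \ref{profile} is the subject of \S\ref{secprofile}, and Theorem \ref{range} that of \S\ref{secrange}. The appendix constructs the Jost solutions of the selfsimilar curve, which are needed only in \S\ref{secprofile}.

\section{The monodromy matrix}\label{secmono}

We first replace $\Z$ by an interval of length comparable to $t$. In \S\ref{subjost} we define the Jost vectors and relate them to $m(t)$. The equation of motion enters in \S\ref{subtime}. Throughout we write
$$p=\cos\tfrac\theta2,\qquad q=\sin\tfrac\theta2,\qquad\hbar=\frac1S,\qquad\gamma=\frac2{2+\hbar}\in[\tfrac12,1].$$
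Except in \S\ref{secprofile}, constants may depend on the model and on the wall. They never depend on the time or on the spectral parameter.

\subsection{Reduction to a finite chain}\label{subfinite}
For an interval $I\subset\Z$, let $\s_n^I$ be the evolution obtained by keeping only the interaction terms contained in $I$. There are $v\geq1$ and $C$, depending only on the model, such that
\begin{equation}\label{LR}
|\langle\s_n^I(t)\rangle-\langle\s_n^{I'}(t)\rangle|\leq Ce^{vt-d},\qquad n\in I\subset I',\quad d=\operatorname{dist}(n,I'\setminus I).
\end{equation}
For quantum interactions of finite range this is the Lieb--Robinson estimate \cite{LR,NOS}. For $S=\infty$, iterating the integral form of \eqref{chain} bounds the difference by $2(4t)^{d-1}/(d-1)!$, which gives \eqref{LR}.

If $I$ lies in one of the two uniform domains, the initial state is stationary for the evolution on $I$. Therefore, for every interval $I'\ni n$,
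\begin{equation}\label{cone}
|\langle\s_n^{I'}(t)\rangle-A^\pm|\leq Ce^{vt+\ell-|n|},\qquad\pm n>\ell .
\end{equation}
In particular the series \eqref{m} converges absolutely.

Fix $t\geq\ell+2$ and set
$$N=\lceil4(v+1)t\rceil,\qquad I=[1-N,N].$$
We use \eqref{LR} for $|n|\leq N/2$ and \eqref{cone} for the other sites. This shows that replacing $\Z$ by $I$ changes $m(t)$ by $O(1)$. In the classical case it also changes $X_n(t)$, for $|n|\leq t$, by $O(1)$. From now on we work on $I$ and drop the superscript. By \eqref{cone},
\begin{equation}\label{ends}
|\langle\s_{1-N}(t')\rangle-A^-|+|\langle\s_N(t')\rangle-A^+|\leq Ce^{-2t},\qquad0\leq t'\leq t .
\end{equation}

The energy $\sum\langle e_n\rangle=E$ and the total spin are conserved. Define
$$W_-=\sum_{n\leq0}(1-A^-\cdot\langle\s_n\rangle),\qquad W_+=\sum_{n\geq1}(1-A^+\cdot\langle\s_n\rangle),\qquad W=W_-+W_+ .$$
Since $|A^--A^+|=2q$, conservation of the total spin gives
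\begin{equation}\label{Wm}
W(t)=W(0)+2q\,m(t),\qquad0\leq W(0)\leq4\ell .
\end{equation}
It is thus enough to estimate $W(t)$.

\subsection{The Jost vectors}\label{subjost}
Let $\mathcal H$ be the Hilbert space of the finite chain, and use the Heisenberg picture. For $S=\infty$ take $\mathcal H=\C$ and $\Psi=1$. We work in $\C^2\otimes\mathcal H$, and identify $x\in\C^2$ with $x\otimes\Psi$. Scalar products are antilinear in the first variable.

With $\sigma$ the vector of Pauli matrices, put $Z_n=\sigma\cdot\s_n$. The spin commutation relations give
\begin{equation}\label{square}
(Z_n+\hbar/2)^2=(1+\hbar/2)^2 .
\end{equation}
Hence $Q_n=\frac\gamma2(1-Z_n)$ is an orthogonal projection. For $w\in\C$ we set
$$\eta=w-1,\qquad L_n(w)=1+\eta Q_n .$$
Then $L_n(w)^{-1}=L_n(1/w)$ and $\|L_n(w)\|\leq\max(1,|w|)$. When $w=e^{i\kappa}$ with $\kappa$ real, $L_n$ is unitary, and we write
$$\omega=|\eta|^2=2-2\cos\kappa .$$
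The monodromy matrices are
$$M_-=L_0\cdots L_{1-N},\qquad M_+=L_N\cdots L_1,\qquad M=M_+M_- .$$

Let $\J(x_1,x_2)=(-\bar x_2,\bar x_1)$. Choose unit vectors $f_\pm\in\C^2$ with $(\sigma\cdot A^\pm)f_\pm=f_\pm$, and put $f^\perp=\J f_+$. The two phases can be chosen so that
$$f_-=pf_++qf^\perp .$$
The Jost vectors are
$$\varphi(w)=M_-(w)f_-,\qquad\psi(w)=M_+(w)^{-1}f_+ .$$
They have norm at most $1$ for $|w|\leq1$ and for $|w|\geq1$ respectively.

\begin{lemma}\label{plancherel}
There are vector valued polynomials $g_\pm$ of degree less than $N$ such that
$$\varphi(w)-f_-=(w-1)g_-(w),\qquad\psi(w)-f_+=(w^{-1}-1)g_+(w^{-1}),$$
and
$$\frac1{2\pi}\int_{-\pi}^\pi\|g_\pm(e^{i\kappa})\|^2d\kappa=\frac\gamma2W_\pm .$$
\end{lemma}

\begin{proof}
If $g$ is a polynomial, then $L_n(f_-+\eta g)=f_-+\eta(L_ng+Q_nf_-)$. On the unit circle,
$$\|L_ng+Q_nf_-\|=\|g+\bar wQ_nf_-\|,$$
and the two terms on the right are orthogonal in $L^2(d\kappa/2\pi)$. So each factor $L_n$ increases the squared $L^2$ norm of $g$ by
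$$\|Q_nf_-\|^2=\tfrac\gamma2(1-A^-\cdot\langle\s_n\rangle).$$
The same argument applies to $\psi(w)=L_1(1/w)\cdots L_N(1/w)f_+$.
\end{proof}

We also need the action of $M_+^{-1}$ on $f^\perp$. View an operator $Y$ on $\C^2\otimes\mathcal H$ as a $2\times2$ matrix in the basis $(f_+,f^\perp)$, and put
$$Y^\sharp=\begin{pmatrix}Y_{22}&-Y_{12}\\-Y_{21}&Y_{11}\end{pmatrix}.$$
Then $\|Y^\sharp\|\leq2\|Y\|$. If the entries of $Y$ commute with those of $Y'$, then $(YY')^\sharp=Y'^\sharp Y^\sharp$. Define
$$\zeta(w)=1+\gamma\eta,\qquad\hat w=1+\frac\eta{1-(1-\gamma)\eta}=w+O(\eta^2).$$
Since $Q_n^\sharp=\gamma-Q_n$, we have $L_n(w)^\sharp=\zeta L_n(\hat w)^{-1}$. Consequently
\begin{equation}\label{qdet}
M_+(w)^\sharp=\zeta(w)^NM_+(\hat w)^{-1}.
\end{equation}
On the unit circle $|\zeta|^2=1-\gamma(1-\gamma)\omega$.

\begin{lemma}\label{crossing}
Let $0<\rho\leq N^{-1/2}$ and $w=e^{i\kappa}$.

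(a) The vector $\psi^\perp(w)=\zeta(w)^NM_+(w)^{-1}f^\perp$ satisfies $\|\psi^\perp\|\leq C$ for all complex $\kappa$ with $|\kappa|\leq\rho$ and $\operatorname{Im}\kappa\geq0$.

(b) We have $\displaystyle\int_{-\rho}^\rho\|\psi(\hat w)-f_+\|^2\,\frac{d\kappa}\omega\leq CW_+$.
\end{lemma}

\begin{proof}
Let $\check w=1+\eta/(1+(1-\gamma)\eta)$ be the preimage of $w$ under $w\mapsto\hat w$. By \eqref{qdet},
$$\psi^\perp(w)=\Big(\frac{\zeta(w)}{\zeta(\check w)}\Big)^NM_+(\check w)^\sharp f^\perp .$$
In the half-disc, $|w|\leq1$ and $\check w=w+O(1/N)$. So both factors are bounded, which proves (a).

For real $|\kappa|\leq\rho$ we have $1/\hat w=\bar w(1+\epsilon(\kappa))$ with $|\epsilon|\leq C/N$, and $|1/\hat w-1|^2\leq C\omega$. Write $g_+(z)=\sum_{j<N}c_jz^j$. Then
$$g_+(1/\hat w)=\sum_{l\geq0}\epsilon(\kappa)^l\sum_{j<N}\binom jlc_j\bar w^j .$$
By Parseval's identity, the $L^2(-\pi,\pi)$ norm of the inner sum is at most $N^l/l!$ times that of $g_+$. We sum over $l$ and apply Lemma \ref{plancherel} to get (b).
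\end{proof}

\subsection{The evolution in time}\label{subtime}
For two neighbouring sites put
$$B_n=Z_n+Z_{n+1}+\hbar,\qquad D_n=Z_{n+1}-Z_n,\qquad\Delta_n=\tfrac12(4-B_n^2)D_n .$$
The operator $\Delta_n$ measures the failure of the Lax equation.

\begin{lemma}\label{lax}
For $|w|=1$,
\begin{equation}\label{evol}
\partial_tM=i\gamma\omega\,(MQ_{1-N}-Q_NM)+\frac i4\gamma^2\eta^2\,\mathcal E,
\end{equation}
where
$$\mathcal E=\sum_{n=1-N}^{N-1}L_N\cdots L_{n+2}\,\Delta_n\,L_{n-1}\cdots L_{1-N}.$$
For all unit vectors $x,y\in\C^2$,
\begin{equation}\label{defect}
|\langle x,\mathcal Ey\rangle|\leq2\lambda E .
\end{equation}
If $S=\infty$, we also have $\|\mathcal E\|\leq\sqrt2\,E^{3/2}$.
\end{lemma}

\begin{proof}
We consider the bond $(n,n+1)$ and omit the index on $B,D,\Delta,e$. From \eqref{square} and the product rule for Pauli matrices we get
\begin{gather*}
BD=-DB=2i\sigma\cdot(\s_n\times\s_{n+1}),\qquad B^2+D^2=(2+\hbar)^2,\\
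Z_{n+1}Z_n=1-e-\tfrac12BD,\qquad e=\tfrac12(2+B)(2+\hbar-B).
\end{gather*}

The time derivative is a sum of derivations, one for each bond. The derivation $\delta$ of our bond is given by $\delta\s_n=-\delta\s_{n+1}=\s_n\times\s_{n+1}$, and it kills the other spins. Thus $\delta B=0$, $\delta e=0$ and $\delta D=iBD$. Since $Q_n+Q_{n+1}$ is a function of $B$,
$$\delta(L_{n+1}L_n)=\frac{\gamma^2\eta^2}4\,\delta(Z_{n+1}Z_n)=-\frac i8\gamma^2\eta^2B^2D .$$
Now $B^2D=4D-2\Delta$ and $\gamma\eta D=-2(L_{n+1}-L_n)$. Therefore
$$\delta(L_{n+1}L_n)=i\gamma\eta\,(L_{n+1}-L_n)+\frac i4\gamma^2\eta^2\Delta .$$
Let $M^{(n)}$ be the product $M$ with the factor $L_n$ omitted. The first term contributes $i\gamma\eta(M^{(n)}-M^{(n+1)})$ to $\partial_tM$. The sum over $n$ telescopes to
$$i\gamma\eta\,(ML_{1-N}^{-1}-L_N^{-1}M)=i\gamma\eta\bar\eta\,(MQ_{1-N}-Q_NM),$$
and \eqref{evol} follows.

We claim that for all vectors $U,V\in\C^2\otimes\mathcal H$,
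\begin{equation}\label{form}
|\langle U,\Delta V\rangle|\leq2\lambda\,\|e^{1/2}U\|\,\|e^{1/2}V\| .
\end{equation}
If $S=\infty$, then $\Delta=eD$ with $\|D\|=\sqrt{2e}\leq2$. This proves the claim, and also the bound on $\|\mathcal E\|$.

Let $S<\infty$. Where the two sites have total spin $j\in\{0,\dots,2S\}$, the eigenvalues of $B$ are $\hbar(j+1)$ and, if $j\geq1$, $-\hbar j$. So every eigenvalue $b$ of $B$ satisfies $\hbar\leq|b|\leq2$ or $b=2+\hbar$. The operator $\Delta$ maps the eigenspace of $b$ into that of $-b$, with norm
$$\tfrac12|4-b^2|\,\big((2+\hbar)^2-b^2\big)^{1/2}.$$
This vanishes for $b=\pm2$ and for $b=2+\hbar$. For the other eigenvalues it equals
$$(4-b^2)^{1/2}\big(e(b)\,e(-b)\big)^{1/2},\qquad e(b)=\tfrac12(2+b)(2+\hbar-b).$$
Since $4-b^2\leq4-\hbar^2=4\lambda^2$, the Cauchy--Schwarz inequality gives \eqref{form}.

Finally, $e_n$ commutes with the unitary operators $L_j$ for $j\neq n,n+1$. By \eqref{form}, the $n$-th term of $\langle x,\mathcal Ey\rangle$ is at most $2\lambda\langle e_n\rangle$. Summing over $n$ gives \eqref{defect}.
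\end{proof}

\section{The diffusive law}\label{secdiff}

For $|w|=1$ we define the scattering coefficients
$$\alpha=\langle f_+,Mf_-\rangle,\qquad\beta=\langle f^\perp,Mf_-\rangle .$$
After some preliminary estimates, we show in \S\ref{subupper} that their slow variation forces $W(t)\lesssim\sqrt t$. In \S\ref{sublower} we show that $\beta$ does vary, and that this forces $W(t)\gtrsim\sqrt t$. We take $t\geq\ell^2+2$.

\subsection{Estimates on the scattering coefficients}
The initial state is a product. So at time zero $\langle x,My\rangle$ is a matrix element of the ordered product of the $2\times2$ matrices $1+\frac\gamma2\eta(1-\sigma\cdot A_n)$. These are normal, with eigenvalues $1$ and $\zeta$. For the sharp wall this gives $\alpha(0)=p$ and $\beta(0)=q\zeta^N$. In general at most $2\ell$ factors are different, each by at most $|\eta|$. Hence
\begin{equation}\label{initial}
\begin{gathered}
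|\alpha(0)-p|+|\beta(0)-q\zeta^N|\leq4\ell|\eta|,\\
|\alpha(0)|^2+|\beta(0)|^2\geq|\zeta|^{4N}\geq1-CN\omega .
\end{gathered}
\end{equation}
By Lemma \ref{lax},
\begin{equation}\label{slow}
|\partial_t\alpha|+|\partial_t\beta|\leq C\omega .
\end{equation}

\subsection{The upper bound: proof of Theorem \ref{main} (i)}\label{subupper}
Let $\rho=N^{-1/2}$, and consider at time $t$ the vector
$$R=Mf_--pf_+-q\zeta^Nf^\perp .$$
For real $|\kappa|\leq\rho$ the vector $Mf_-$ has norm one. By \eqref{initial} and \eqref{slow},
\begin{equation}\label{R}
\|R\|^2=(1-|\alpha|^2-|\beta|^2)+|\alpha-p|^2+|\beta-q\zeta^N|^2\leq CN\kappa^2 .
\end{equation}
Here we used $\ell^2\leq t\leq N$ and $\omega\leq\kappa^2\leq1/N$.

With $w=e^{i\kappa}$, define the entire functions
$$U(\kappa)=\frac{\varphi-q\psi^\perp-pf_+}\kappa,\qquad V(\kappa)=\frac{p\,(\psi-f_+)}\kappa .$$
Both numerators vanish at $\kappa=0$. We have $U-V=M_+^{-1}R/\kappa$, so \eqref{R} gives
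$$\|U-V\|\leq C\sqrt N\qquad\text{on }[-\rho,\rho].$$

The scalar function $\langle V(\bar\kappa),U(\kappa)\rangle$ is holomorphic. On the upper half of the circle $|\kappa|=\rho$ it is bounded by $C\rho^{-2}$. This follows from Lemma \ref{crossing} (a) and from the bounds on $\varphi$ inside, and on $\psi$ outside, the unit disc. By Cauchy's theorem,
$$\Big|\int_{-\rho}^\rho\langle V,U\rangle\,d\kappa\Big|\leq\frac C\rho=C\sqrt N .$$
Therefore
$$\int_{-\rho}^\rho\|V\|^2d\kappa\leq C\sqrt N+C\sqrt{N\rho}\,\Big(\int_{-\rho}^\rho\|V\|^2d\kappa\Big)^{1/2}.$$
Since $N\rho=\sqrt N$, we conclude that $\int_{-\rho}^\rho\|V\|^2d\kappa\leq C\sqrt N$.

For $\rho\leq|\kappa|\leq\pi$ we use only $\|\psi-f_+\|\leq2$. Lemma \ref{plancherel} now gives
$$\pi\gamma W_+(t)=\int_{-\pi}^\pi\|\psi-f_+\|^2\,\frac{d\kappa}\omega\leq\frac C{p^2}\sqrt N+\frac C\rho\leq C\sqrt t ,$$
because $p>0$. The reflection $n\mapsto1-n$ preserves the chain and exchanges the two sides, so $W_-(t)$ obeys the same bound. In view of \eqref{Wm}, part (i) is proved.

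\subsection{The lower bound: proof of Theorem \ref{main} (ii)}\label{sublower}
By hypothesis $\varepsilon=q-\lambda E/2$ is positive. We first evaluate the two boundary terms in the equation for $\beta$, at times $t'\in[0,t]$. By \eqref{ends},
$$\|Q_{1-N}f_-\|^2=\tfrac\gamma2(1-A^-\cdot\langle\s_{1-N}\rangle)\leq Ce^{-2t}.$$

For the other end, choose the axes so that $(f_+,f^\perp)$ is the standard basis of $\C^2$. Then $A^+$ is the third axis. Let $s^1,s^2,s^3$ be the components of $\s_N$, and $s^\pm=s^1\pm is^2$. The second row of $Q_N$ is $\frac\gamma2(-s^+,1+s^3)$. Hence
$$\langle f^\perp,Q_NMf_-\rangle=\gamma\beta-\frac\gamma2\langle(1-s^3)f^\perp,Mf_-\rangle-\frac\gamma2\langle f_+,s^+Mf_-\rangle .$$
We have
$$(1-s^3)^2\leq2(1-s^3),\qquad s^-s^+=(1-s^3)(1+\hbar+s^3)\leq4(1-s^3).$$
So $\|(1-s^3)\Psi\|+\|s^+\Psi\|\leq Ce^{-t}$ by \eqref{ends}. Moreover $s^+$ commutes with all the factors of $M$ except $L_N$, so that $\|[s^+,M]\|\leq C|\eta|$. It follows that
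$$\langle f^\perp,Q_NMf_-\rangle=\gamma\beta+O(|\eta|+e^{-t}).$$
Inserting these estimates and \eqref{defect} in \eqref{evol}, we obtain on $[0,t]$
\begin{equation}\label{beta}
|\partial_{t'}\beta+i\gamma^2\omega\beta|\leq\gamma^2\omega\,\frac{\lambda E}2+C\omega\,(|\eta|+e^{-t}).
\end{equation}

By \eqref{initial} and \eqref{slow}, on the same interval $\beta=q\zeta^N+O(|\eta|+\omega t)$. Also $|\zeta|^N\geq1-C\omega t$. Integrating \eqref{beta} therefore gives
$$|\beta(t)-\beta(0)|\geq\gamma^2\omega t\,\big(\varepsilon-C(\omega t+|\eta|+e^{-t})\big).$$
Take $\rho=\delta t^{-1/2}$, with a constant $\delta$ so small that $\rho\leq N^{-1/2}$ and $C\delta^2\leq\varepsilon/4$. For large $t$ and $|\kappa|\leq\rho$, the right-hand side is at least $\gamma^2\varepsilon\omega t/2$. Using \eqref{initial} again, we find for large $t$
\begin{equation}\label{moves}
\int_{-\rho}^\rho|\beta(t)-q\zeta^N|^2\,\frac{d\kappa}\omega\geq c\,t^2\rho^3-C\rho\geq c'\sqrt t .
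\end{equation}

It remains to bound this integral by $W(t)$. We split
$$\beta=\langle f^\perp,M_+(\varphi-f_-)\rangle+\langle f^\perp,M_+f_-\rangle .$$
By the definition of $\sharp$ and by \eqref{qdet}, the last term equals
$$\langle qf_+-pf^\perp,M_+^\sharp f_+\rangle=\zeta^N\langle qf_+-pf^\perp,\psi(\hat w)\rangle .$$
Since $|\zeta|\leq1$,
$$|\beta(t)-q\zeta^N|\leq\|\varphi(w)-f_-\|+\|\psi(\hat w)-f_+\| .$$
By Lemma \ref{plancherel} and Lemma \ref{crossing} (b), the integral in \eqref{moves} is at most $CW(t)$. Thus $W(t)\geq c\sqrt t$ for large $t$. Together with \eqref{Wm}, this completes the proof of Theorem \ref{main}.

\section{The comparison with the selfsimilar solution}\label{secprofile}

Here $S=\infty$, so that $\gamma=1$ and $\zeta=w$. We compare first the scattering coefficients of the chain with those of $\chi$, and then the Jost vectors. The distance between the two curves is recovered from a dispersion relation. In this section the constants depend only on an upper bound $\theta_0<\pi$ for $\theta$.

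We fix $t\geq\ell+2$ and $|n|\leq t$, and use the variable $k$ defined by
$$w=\frac{1+ik/2}{1-ik/2}.$$
It maps the upper half-plane to the unit disc. For real $k$,
\begin{equation}\label{kappa}
|\eta|\leq|k|,\qquad|\kappa-k|\leq|k|^3,\qquad|\omega-k^2|\leq k^4 .
\end{equation}
The following lemma, proved in the appendix, provides the Jost vectors of $\chi$.

\begin{lemma}\label{reference}
For $t\geq1$ and $x\in\mathbb R$ there are entire functions $\varphi_0,\psi_0:\C\to\C^2$ with the following properties.

(a) For real $k$ they are unit vectors, and $\varphi_0=p\psi_0+b_0\J\psi_0$ with $b_0=qe^{i(kx-k^2t)}$.

(b) For $\operatorname{Im}k\geq0$ we have $|\varphi_0(k)|\leq1$ and $|\psi_0(\bar k)|\leq1$.

(c) $\varphi_0(0)=f_-$, $\psi_0(0)=f_+$, and $\varphi_0'(0)=-\frac i2\sigma\cdot(\chi(t,x)-xA^-)f_-$.

(d) $|\varphi_0(k)|+|\psi_0(k)|\leq C$ for $|k|\leq1/(t+|x|)$.
\end{lemma}

We apply it with $x=n$, and write $\psi_0^\perp(k)=\J\psi_0(\bar k)$, which is entire.

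\subsection{The scattering data}
We now cut the chain at the site $n$, and redefine
$$\varphi=L_n\cdots L_{1-N}f_-,\qquad\psi=(L_N\cdots L_{n+1})^{-1}f_+,$$
$$\psi^\perp=w^{N-n}(L_N\cdots L_{n+1})^{-1}f^\perp .$$
Since $wL_j^{-1}=Q_j+w(1-Q_j)$, both $\varphi$ and $\psi^\perp$ are polynomials in $w$, bounded by $1$ in the unit disc. We have $\J Q_j=(1-Q_j)\J$, and so $\psi^\perp=\J\psi$ for real $k$. Consequently
\begin{equation}\label{scatt}
\varphi=\alpha\psi+b\,\J\psi,\qquad b=w^{n-N}\beta,\qquad k\in\mathbb R .
\end{equation}

By Lemma \ref{lax} and \eqref{ends}, the vector $y=Mf_-$ satisfies on $[0,t]$
$$\partial_{t'}y=-\frac{i\omega}2(1-\sigma\cdot A^+)\,y+O\big(\omega(E^{3/2}+e^{-t})\big).$$
With \eqref{initial} this gives
$$|\alpha(t)-p|+|\beta(t)-qw^Ne^{-i\omega t}|\leq C\big(\ell|\eta|+\omega(E^{3/2}t+1)\big).$$
Put $d(k)=|\alpha-p|+|b-b_0|$. By \eqref{kappa}, for all real $k$,
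\begin{equation}\label{d}
d(k)\leq C\min\big(1,\ \ell|k|+(E^{3/2}t+1)k^2+t|k|^3+tk^4\big).
\end{equation}

\subsection{A function with a small jump}
Writing matrices by columns, we set
$$F_+(k)=(\varphi,\psi^\perp)\,(\varphi_0,\psi_0^\perp)^{-1},\qquad F_-(k)=\J F_+(\bar k)\J^{-1}.$$
By Lemma \ref{reference} (a), the determinant of $(\varphi_0,\psi_0^\perp)$ equals $p$ on the real line, hence everywhere. Thus $F_\pm$ is holomorphic near the closed half-plane $\pm\operatorname{Im}k\geq0$, and bounded there. Also $F_\pm(0)=I$. Both functions are holomorphic and bounded by $C$ in the disc $|k|\leq1/N$. This follows from (d), and from the bound $1+C/N$ on each of the at most $2N$ factors defining $\varphi$ and $\psi^\perp$.

For real $k$, let $\Lambda\in SU(2)$ be the matrix that sends $\psi_0$ to $\psi$. It commutes with $\J$. Hence $(F_+-\Lambda)\J\psi_0=0$, and by \eqref{scatt},
$$p\,(F_+-\Lambda)\psi_0=(F_+-\Lambda)\varphi_0=(\alpha-p)\psi+(b-b_0)\J\psi .$$
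So $\|F_+-\Lambda\|\leq d/p$. Conjugation by $\J$ gives the same bound for $F_--\Lambda$. Therefore
\begin{equation}\label{jump}
\|F_+(k)-F_-(k)\|\leq\frac2p\,d(k),\qquad k\in\mathbb R .
\end{equation}

\subsection{The dispersion relation: proof of Theorem \ref{profile}}
We integrate $(F_\pm-I)/k^2$ around the corresponding half-plane and subtract. This gives
$$\pi i\,\big(F_+'(0)+F_-'(0)\big)=\mathrm{p.v.}\int_{\mathbb R}\frac{F_+(k)-F_-(k)}{k^2}\,dk .$$
By Cauchy's estimates, the second derivatives of $F_\pm$ are $O(N^2)$ for $|k|\leq N^{-2}$. So this interval contributes $O(1)$ to the principal value. On its complement we use \eqref{d}, \eqref{jump} and
$$\int_{\mathbb R}\min(1,\mu|k|^j)\,\frac{dk}{k^2}=C_j\mu^{1/j}\qquad(j\geq2).$$
The term $\ell|k|$ contributes $O(\ell\log N)$. The same two estimates also give $\|F_+'(0)-F_-'(0)\|\leq C\ell$. Altogether,
\begin{equation}\label{Fprime}
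\|F_+'(0)\|\leq C\big(E^{3/4}t^{1/2}+t^{1/3}+\ell\log t\big).
\end{equation}

In the finite chain the endpoint $X_{-N}$ does not move, and it equals $-NA^-+O(\ell)$. Differentiating with respect to $k$,
$$\varphi'(0)=i\sum_{j\leq n}Q_jf_-=-\frac i2\,\sigma\cdot\big(X_n(t)-nA^-+O(\ell)\big)f_- .$$
From $\varphi=F_+\varphi_0$ and Lemma \ref{reference} (c) we get
$$F_+'(0)f_-=-\frac i2\,\sigma\cdot\big(X_n(t)-\chi(t,n)+O(\ell)\big)f_- .$$
For a real vector $u$ we have $|(\sigma\cdot u)f_-|=|u|$. Hence \eqref{Fprime} proves \eqref{rate}.

To obtain \eqref{tangent}, put $T_n=T(n/\sqrt t)$ and write
$$|\s_n-T_n|^2=2(T_n-\s_n)\cdot T_n .$$
In the range $|n|\leq K\sqrt t$, the total variation of $T_n$ is at most $2aK$. The partial sums of $T_n-\s_n$ are bounded by $2\sup_n|X_n(t)-\chi(t,n)|+C(K)$. A summation by parts and \eqref{rate} finish the proof.

\section{Interactions of finite range}\label{secrange}

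In this section we prove Theorem \ref{range}. The reduction of \S\ref{subfinite} applies without change, and the hypotheses on $h$ are invariant under reflection. In \S\ref{subupper} the equation of motion was used only through \eqref{slow}, and only for $N\omega\leq1$. So it suffices to prove, for unit vectors $x,y\in\C^2$, that
\begin{equation}\label{goal}
|\partial_t\langle x,My\rangle|\leq C\omega\qquad\text{when }|w|=1\text{ and }N\omega\leq1 .
\end{equation}

Let $P$ be the projection on the kernel of $h$, and $\Pi=1-P$. Since $\Pi\leq Ch$, conservation of the energy gives $\sum_n\langle\Pi_n\rangle\leq C$ for the translates of $\Pi$. We denote by $O_1$ any operator on $\C^2$ and the sites $0,\dots,r$ that is bounded uniformly for $|w|=1$ and satisfies $PO_1P=0$. We denote by $O_2$ any such operator with $O_2=\Pi O_2\Pi$.

Suppose that the translate by $n$ of such an operator replaces the block $L_{n+r}\cdots L_n$ in $\langle x,My\rangle$. The projection $\Pi_n$ commutes with the remaining factors. So the result is $O(\langle\Pi_n\rangle^{1/2})$ for $O_1$, and $O(\langle\Pi_n\rangle)$ for $O_2$. After summation over $n$,
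\begin{equation}\label{types}
O_1\text{ contributes }O(\sqrt N),\qquad O_2\text{ contributes }O(1).
\end{equation}

Let $\mathcal L=L_r\cdots L_0$ and $Y=\sum_{0\leq j<l\leq r}\s_j\times\s_l$. The operator $h$ commutes with the total spin of the block and with its square. Expanding in powers of $\eta$, we find
\begin{equation}\label{block}
i[h,\mathcal L]=-\frac i4\gamma^2\eta^2\,\sigma\cdot i[h,Y]+\eta^3O_1 .
\end{equation}

We claim that there are real numbers $u_j$ with $\sum u_j=0$ such that
\begin{equation}\label{linear}
\sigma\cdot i[h,Y]=\sum_{j=0}^ru_jZ_j+O_2 .
\end{equation}
Let $\Omega$ be the highest weight vector of the block, and $Y^\pm=Y^1\pm iY^2$. By weight considerations, $[h,Y^+]\Omega=[h,Y^3]\Omega=0$, and
$$i[h,Y^-]\Omega=\sum_ju_js_j^-\Omega$$
for some numbers $u_j$. They are real, because $h$ and $iY^-$ are real matrices. Their sum vanishes, because this vector lies in the range of $h$, and so is orthogonal to $\sum_js_j^-\Omega$.

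Thus all three components of $i[h,Y]-\sum u_j\s_j$ annihilate $\Omega$. By covariance they annihilate all rotations of $\Omega$, and these span the range of $P$. The components are self-adjoint, so \eqref{linear} follows.

Let $\mathcal L^{(j)}$ be the product $\mathcal L$ with $L_j$ omitted. Permutations of the sites act trivially on the range of $P$. Hence neither $P\mathcal L^{(j)}P$ nor $PZ_jP$ depends on $j$. Using $\sum u_j=0$, we get
$$\sum_ju_j\mathcal L^{(j)}=\frac\gamma2\,\eta\sum_ju_jZ_j+\eta^2O_1 .$$
With \eqref{block} and \eqref{linear}, this yields
$$i[h,\mathcal L]=-\frac i2\gamma\eta\sum_ju_j\mathcal L^{(j)}+\eta^2O_2+\eta^3O_1 .$$

By \eqref{types}, the last two terms contribute $O(\omega+\omega\sqrt{N\omega})$ to $\partial_t\langle x,My\rangle$. The first one contributes a matrix element of
$$-\frac i2\gamma\eta\sum_n\sum_ju_jM^{(n+j)}=-\frac i2\gamma\eta\sum_n\sum_ju_j\,(M^{(n+j)}-M).$$
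In the last sum, the total coefficient of $M^{(l)}-M$ vanishes unless $l$ is within distance $r$ of an end of the chain. Since $\|M^{(l)}-M\|\leq|\eta|$, this contribution is $O(\omega)$. This proves \eqref{goal}, and with it Theorem \ref{range}.

\section{Appendix}

We prove Lemma \ref{reference}. By the scaling $(x,k)\mapsto(x/\sqrt t,k\sqrt t)$ we may assume $t=1$, provided that (d) is proved for all $k$ with $|k|\leq1$ and $|kx|\leq1$.

By \eqref{GRV}, the Darboux vector $\frac\xi2T+a\mathbf b$ of the curve equals $G/2$. Let $\mathcal R(\xi)\in SU(2)$ solve
\begin{equation}\label{frame}
\mathcal R'=-\frac i4(\sigma\cdot G)\,\mathcal R,\qquad\mathcal R(0)=I .
\end{equation}
Conjugation by $\mathcal R(\xi)$ sends the Frenet frame at $0$ to the Frenet frame at $\xi$. Hence
\begin{equation}\label{body}
\mathcal R'=-\frac i4\,\mathcal R\ \sigma\cdot\big(\xi T(0)+2a\mathbf b(0)\big).
\end{equation}
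In particular $\mathcal R$ extends to an entire function with determinant one. Define
$$\Phi(x,k)=\mathcal R(x)\mathcal R(x-2k)^{-1},$$
$$\varphi_0=e^{\frac i2(kx-k^2)}\Phi f_-,\qquad\psi_0=e^{\frac i2(kx-k^2)}\Phi f_+ .$$

For real $k$ the matrix $\Phi$ is in $SU(2)$ and commutes with $\J$. Then (a) follows from $f_-=pf_++q\J f_+$. By \eqref{frame} we have $\partial_k\Phi(x,0)=-\frac i2\sigma\cdot G(x)$, which gives (c). Gronwall's lemma applied to \eqref{body} gives
$$\|\Phi(x,k)\|\leq e^{C|k|(|x|+|k|+a)},$$
and hence (d).

It remains to prove (b). By \eqref{body}, $\partial_x\Phi=-\frac{ik}2(\sigma\cdot T(x))\Phi$. So $\varphi_0$ and $\psi_0$ both solve
\begin{equation}\label{ode}
\partial_xy=\frac{ik}2\,(1-\sigma\cdot T(x))\,y .
\end{equation}
For real $k$, the matrix $\Phi(x,k)$ is the propagator of \eqref{frame} from $x-2k$ to $x$. By \eqref{GRV} and Duhamel's formula,
$$\Phi(x,k)=\exp\Big(-\frac i2(kx-k^2)\,\sigma\cdot A^\pm\Big)+o(1),\qquad x\to\pm\infty .$$
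Thus $\varphi_0\to f_-$ as $x\to-\infty$, and $\psi_0\to f_+$ as $x\to+\infty$.

For $x_0<x$, let $y_{x_0}$ be the solution of \eqref{ode} with value $f_-$ at $x_0$. It is entire in $k$. Since $1-\sigma\cdot T\geq0$, we have $|y_{x_0}(x,k)|\leq1$ for $\operatorname{Im}k\geq0$. For real $k$ the flow of \eqref{ode} is unitary, so $y_{x_0}(x,k)\to\varphi_0(x,k)$ as $x_0\to-\infty$.

By dominated convergence, the Poisson integral of $\varphi_0(x,\cdot)|_{\mathbb R}$ is a limit of holomorphic functions bounded by $1$. It is therefore holomorphic and bounded by $1$ in the upper half-plane. It is also continuous up to the real line, where it agrees with the entire function $\varphi_0$. By the reflection principle the two coincide. The same argument, started from $+\infty$, bounds $\psi_0$ in the lower half-plane. This proves (b).

\end{document}
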